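\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite,indentfirst}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Riemann--Hilbert Problem}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{\LARGE\bf Vector Modified Korteweg--de Vries Equation: Inverse Scattering and Soliton Resolution for All Finite-Energy Data}
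\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the inverse scattering transform of the real vector modified Korteweg--de Vries equation to all initial data in $H^1(\R)$, and we prove soliton resolution in the uniform norm for all such data. No spatial weight and no spectral assumption is imposed. The transmission coefficient may have infinitely many poles of arbitrary orders, singularities on the real axis and a singular inner factor in its denominator, and soliton velocities may coincide. A pole of order $m$ splits into exactly $m$ simple-pole waves that separate logarithmically in time. We compute their positions and polarizations from the scattering data, except in one degenerate configuration, where the positions are found up to a bounded error.
\end{abstract}

\section{Introduction}

Solitons are localized waves that survive propagation and collision. Since the work of Zabusky and Kruskal \cite{ZK} they have been expected to govern general solutions as well: after a long time, a solution should look like a sum of solitons and a remainder that disperses. This is the soliton resolution conjecture. For integrable equations it is usually studied through the inverse scattering transform (IST) \cite{ZS,AKNS} and the steepest descent method for Riemann--Hilbert (RH) problems \cite{DZ}.

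In the IST, solitons come from poles of the transmission coefficient, and for focusing equations these poles can be multiple. For reflectionless solutions of scalar equations, a multiple pole produces a train of solitons that separate logarithmically \cite{WO,Olm,Sch,ZL}. In the presence of radiation, resolution was proved for the nonlinear Schr\"odinger (NLS) equation by Borghese, Jenkins and McLaughlin \cite{BJM}, and for the scalar modified Korteweg--de Vries (mKdV) equation by Chen and Liu \cite{CL}. Both works require weighted Sobolev data with finitely many simple poles and no real singularities. For NLS, finitely many multiple poles were admitted in \cite{WCF} and certain real singularities in \cite{Kam}. Such hypotheses are not automatic, since poles can accumulate at the real axis even for Schwartz potentials \cite{Zhou}. Recent work dispenses with genericity or with weights for the Benjamin--Ono equation \cite{GGM} and the defocusing NLS equation \cite{XChen}, whose Lax operators are self-adjoint.

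In multi-component systems a soliton also carries a polarization, which changes in collisions \cite{Man}. Ling and Su \cite{LS} proved nonlinear stability of simple-pole multi-solitons for the two-component NLS and mKdV equations. Huang, Ling and Su \cite{HLS} obtained long-time asymptotics for the two-component NLS equation with generic weighted data. An IST allowing arbitrary spectral singularities is available for weighted data \cite{Zhou,JLiu}, but those works do not treat the long-time behavior.

We study the vector mKdV equation
\begin{equation}\label{eq}
q_t+q_{xxx}+3\left(q_xq^{\mathrm T}q+qq^{\mathrm T}q_x\right)=0,\qquad q(x,t)\in\R^n .
\end{equation}
The closest earlier work is that of Yang, Liu and Shen \cite{YLS}. For rapidly decaying data with finitely many poles, none of them real, they formulated an RH problem with higher-order residue conditions and proved its unique solvability. They then constructed multi-pole solitons and illustrated the dynamics by plots. We prove the following for every $n\ge1$ and every initial datum in $H^1(\R)$.
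\begin{enumerate}
\item The solution is recovered from a uniquely solvable RH problem, which reduces to that of \cite{YLS} under their assumptions (Theorem \ref{thm:inv}).
\item As $t\to\infty$, the solution is, uniformly in $x$, a convergent sum of simple-pole solitons, breathers and their bound states, up to $o(1)$. A pole $\xi+\ii\eta$ of order $m$ contributes once on each of the curves
\[
x=(4\eta^2-12\xi^2)t+\frac{m-1-2l}{2\eta}\log t,\qquad l=0,\dots,m-1,
\]
and nowhere else (Theorem \ref{thm:main}(a)).
\item The positions, phases and polarizations are given by a formula in the scattering data, unless a certain singular measure has an atom exactly at a stationary phase point (Theorem \ref{thm:main}(b), Corollary \ref{cor:train}). This exception never occurs for solitons of positive velocity, or for the data of \cite{YLS}.
\end{enumerate}
As far as we know, the second statement is new even for $n=1$, and for $n\ge2$ the third is new even for the reflectionless solutions of \cite{YLS}. Unlike the results for generic weighted data, ours give no decay rate and no profile for the radiation.

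The proof does not use steepest descent. We treat Jost solutions as bounded analytic functions, as is done in nonlinear Fourier analysis \cite{Tsai,ABOT}, and classify all limits of translates of the solution. That strategy goes back to Martel and Merle \cite{MM}, and the idea that such limits are reflectionless is modelled on Remling's theorem for Jacobi matrices \cite{Rem}. Multiple poles are handled by Pad\'e approximation of the exponential. The singular factor is handled by a boundary version of the classical Wronskian argument for Pad\'e approximants.

Section \ref{sec:dir} treats the direct problem and Section \ref{sec:inv} the inverse problem. Section \ref{sec:res} proves soliton resolution and works out explicit cases.

We use the following notation. We write $\lambda=\xi+\ii\eta$, and $H^\infty$ denotes the bounded analytic scalar or matrix functions on the upper half-plane $\CC^+$. Their values on $\R$ are nontangential limits, and $F(\ii\infty)=\lim_{\eta\to\infty}F(\ii\eta)$. For a matrix $A$, we denote by $\ad[A]$, $A^\dagger$ and $|A|$ the adjugate, the conjugate transpose and the operator norm. If $A$ has $n+1$ rows, $A_{\mathrm U}$ is the first row, $A_{\mathrm D}$ consists of the other rows, and $A_{\mathrm{DL}}$ is the first column of $A_{\mathrm D}$. The standard basis vectors are $e_s$, and a prime means $\partial_\lambda$. The relation $A_j\asymp B_j$ means that the ratio is bounded above and below by positive constants. Standard facts on $H^\infty$ are taken from \cite[Chapters I--II]{Gar}.

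\section{Direct scattering problem}\label{sec:dir}

\subsection{Jost solutions}

Equation \eqref{eq} is the compatibility condition of the Lax pair \cite{YLS}
\begin{equation}\label{lax}
\psi_x=(-\ii\lambda\sigma+Q)\psi,\qquad \psi_t=(-4\ii\lambda^3\sigma+\tilde Q)\psi,
\end{equation}
where $\sigma=\diag(1,-I)$ and
\[
Q=\begin{pmatrix}0&-q^{\mathrm T}\\ q&0\end{pmatrix},\qquad
\tilde Q=4\lambda^2Q+2\ii\lambda\sigma(Q_x-Q^2)+2Q^3-Q_{xx}+[Q_x,Q].
\]
Fix the time for now. We seek solutions $\ee^{-\ii\lambda x}u$ and $\ee^{\ii\lambda x}w$ of the first equation, where $u$ has one column and $w$ has $n$ columns. Thus
\begin{equation}\label{ode}
u_x=\big(\diag(0,2\ii\lambda I)+Q\big)u,\qquad w_x=\big(\diag(-2\ii\lambda,0)+Q\big)w .
\end{equation}

\begin{theorem}\label{thm:jost}
Let $q\in H^1(\R;\R^n)$. For $\lambda\in\CC^+$, \eqref{ode} has unique solutions with $u\to e_1$ as $x\to-\infty$ and $w\to(e_2,\dots,e_{n+1})$ as $x\to+\infty$. The matrix $U=(u,w)$ is analytic in $\lambda$, depends continuously on $q$, and has the following properties.
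\begin{enumerate}
\item[(i)] $|u|\le1$ and $w^\dagger w\le I$ in $\CC^+$, with equality almost everywhere on $\R$.
\item[(ii)] $U(x;\ii\eta)=I+O(\eta^{-1/2})$ as $\eta\to\infty$, with a constant depending only on $\|q\|_2$. Moreover $q(x)=\lim_{\eta\to\infty}2\eta\,U_{\mathrm{DL}}(x;\ii\eta)$.
\item[(iii)] $a=\det U$ is independent of $x$, $|a|\le1$, and $|1-a|\le\|q\|_2^2/(2\eta)$.
\item[(iv)] The entries of $u(x;\cdot)$ have no common nonconstant inner factor. The same holds for the $n\times n$ minors of $w(x;\cdot)$.
\end{enumerate}
\end{theorem}

\begin{proof}
First replace $q$ by $q\mathbf 1_{[-R,R]}$. Then $u$ and $w$ exist and are entire. The identities $\partial_x|u|^2=-4\eta|u_{\mathrm D}|^2$ and $\partial_x(w^\dagger w)=4\eta\,w_{\mathrm U}^\dagger w_{\mathrm U}$ give the inequalities in (i). We also have
\begin{equation}\label{volt}
u_{\mathrm D}(x)=\int_{-\infty}^x\ee^{2\ii\lambda(x-x')}q(x')u_{\mathrm U}(x')\,\dd x',\qquad
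u_{\mathrm U}(x)=1-\int_{-\infty}^xq^{\mathrm T}u_{\mathrm D}\,\dd x',
\end{equation}
and similar equations for $w$. Let $N_-(x)$ and $N_+(x)$ be the $L^2$ norms of $q$ on $(-\infty,x)$ and $(x,\infty)$. The Cauchy--Schwarz and Young inequalities give
\begin{equation}\label{est}
|u_{\mathrm D}|\le\frac{N_-}{2\sqrt\eta},\quad |1-u_{\mathrm U}|\le\frac{N_-^2}{2\eta},\quad
|w_{\mathrm U}|\le\frac{N_+}{2\sqrt\eta},\quad |I-w_{\mathrm D}|\le\frac{N_+^2}{2\eta}.
\end{equation}
Let $R\to\infty$. The theorems of Montel and Arzel\`a--Ascoli give analytic limits that solve \eqref{ode} and obey the same bounds.

Any solution with $u\to e_1$ satisfies \eqref{volt}, which is a contraction for $u_{\mathrm U}\in L^\infty(-\infty,x)$ once $N_-(x)^2<2\eta$. So $u$ is unique, and likewise $w$. Compactness and uniqueness give continuity in $q$. Part (ii) follows from \eqref{volt} and \eqref{est}. Part (iii) follows from Abel's formula and $a=\lim_{x\to+\infty}u_{\mathrm U}$.

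Next, $|u-e_1|^2\le2\operatorname{Re}(1-u_{\mathrm U})$. The right side is bounded, nonnegative and harmonic, and is at most $N_-^2/\eta$. Poisson's formula at $\lambda=\ii\eta$, with $\eta\to\infty$, gives
\[
\int_\R|u(x;\xi)-e_1|^2\,\dd\xi\le\pi N_-(x)^2 .
\]
The transfer matrices of \eqref{ode} are entire in $\lambda$ and unitary on $\R$, so $|u(x;\xi)|$ does not depend on $x$. Letting $x\to-\infty$ shows that it equals $1$ almost everywhere. The same argument applied to $wf$, for constant unit vectors $f$, completes (i).

Finally, let an inner function $\Theta_1$ divide all entries of $u(x;\cdot)$. By (ii) it has no factor $\ee^{\ii c\lambda}$ with $c>0$. The transfer matrix from $x$ to $x'$ lies in $H^\infty$ after multiplication by $\ee^{2\ii|x-x'|\lambda}$. Hence $\Theta_1$ divides $u(x';\cdot)$ for every $x'$. Then $|\Theta_1|\ge|u_{\mathrm U}(x';\cdot)|\to1$ as $x'\to-\infty$, so $\Theta_1$ is constant. For the minors of $w$, use the $n$th exterior power of the transfer matrix and $\det w_{\mathrm D}\to1$.
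\end{proof}

\subsection{Time evolution}

By a \emph{solution} of \eqref{eq} we mean a function $q\in C([0,\infty);H^1)$ that, for each $T$, is a limit in $C([0,T];H^1)$ of classical solutions belonging to $C([0,T];H^k)$ for all $k$. Conservation of $\int|q|^2$ and $\int(|q_x|^2-|q|^4)$, with the Gagliardo--Nirenberg inequality, gives
\begin{equation}\label{H1}
\sup_{t\ge0}\|q(\cdot,t)\|_{H^1}<\infty .
\end{equation}
Every datum in $H^1$ generates such a solution. Indeed, Kenig, Ponce and Vega \cite{KPV} proved local well-posedness of the scalar equation in $H^s$, $s\ge1/4$, with persistence of regularity. Their contraction estimate is trilinear and applies to each monomial $q_iq_j\partial_xq_k$ in \eqref{eq}, and \eqref{H1} makes the solution global. Below we use only the definition and \eqref{H1}.

Put $\theta(x,t;\lambda)=\lambda x+4\lambda^3t$ and $U_0=(u_0,w_0)=U(0,0;\cdot)$.

\begin{prop}\label{prop:time}
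Let $q$ be a solution. For each $(x,t)$ there is an entire matrix function $\Psi(x,t;\cdot)$, unitary on $\R$, such that
\begin{equation}\label{evol}
U(x,t;\lambda)=\Psi(x,t;\lambda)U_0(\lambda)\ee^{\ii\theta\sigma}.
\end{equation}
The function $a$ is independent of $t$. With $\beta=w_0^\dagger u_0$, we have almost everywhere on $\R$
\begin{equation}\label{beta}
w^\dagger u=\ee^{2\ii\theta}\beta,\qquad |a|^2+|\beta|^2=1 .
\end{equation}
\end{prop}

\begin{proof}
For a smooth solution, let $\Psi$ solve \eqref{lax} with $\Psi(0,0)=I$. The first column $\tilde u$ of the right side of \eqref{evol} solves \eqref{ode}, equals $u$ at $t=0$, and satisfies $\tilde u_t=(\diag(0,8\ii\lambda^3I)+\tilde Q)\tilde u$. As $|x|\to\infty$, $\tilde Q\to0$ locally uniformly in $t$. So $\tilde u\to e_1$ as $x\to-\infty$ for every $t$, and $\tilde u=u$. The other columns are treated in the same way. Since $Q$ and $\tilde Q$ are traceless, $a$ is conserved.

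By Montel's theorem, these conclusions pass to a general solution if $\Psi$ is bounded, on compact sets of $(x,t,\lambda)$, in terms of the bound \eqref{H1} alone. To see this, take a smooth $\chi\ge0$ with $\int\chi=1$. Choose its support so close to $0$ that the transfer matrix of the first equation in \eqref{lax}, from $0$ to any point of the support, is within $1/2$ of $I$. Then $Y(t)=\int\chi\Psi\,\dd x$ satisfies $|\Psi|\le3|Y|$ on the support. Differentiate $Y$ in $t$, and integrate the term with $Q_{xx}$ by parts once. This gives $|Y_t|\le C|Y|$, and Gronwall's inequality in $t$ and then in $x$ gives the bound.

The first identity in \eqref{beta} follows from \eqref{evol}. The second follows from $|a|^2=\det(U^\dagger U)$ and Theorem \ref{thm:jost}(i).
\end{proof}

\subsection{Discrete spectrum and singular factor}

The transmission coefficient is $1/a$. Let $\lambda_k=\xi_k+\ii\eta_k$ be the distinct zeros of $a$ in $\CC^+$, with multiplicities $m_k\ge1$. There may be none, finitely many or infinitely many. They are symmetric under $\lambda\mapsto-\bar\lambda$ because $q$ is real. Let $\rho$ be the singular measure in the canonical factorization of $a$, and put
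\[
\dd\nu=-\log|a(\xi)|\,\dd\xi+\dd\rho,\qquad b_k(\lambda)=\frac{\lambda-\lambda_k}{\lambda-\bar\lambda_k}.
\]
Apply Fatou's lemma to $-\eta\log|a(\ii\eta)|$ as $\eta\to\infty$, and use Theorem \ref{thm:jost}(iii). This shows that $a$ has no exponential factor and that
\begin{equation}\label{trace}
2\sum_km_k\eta_k+\frac{\nu(\R)}\pi\le\frac12\|q\|_2^2 .
\end{equation}
No convergence factors are therefore needed, and since $a(\ii\infty)=1$,
\begin{equation}\label{fact}
a(\lambda)=\prod_kb_k(\lambda)^{m_k}\exp\left(\frac\ii\pi\int_\R\frac{\dd\nu(\xi')}{\xi'-\lambda}\right).
\end{equation}
Let $S$ be the exponential in \eqref{fact} with $\nu$ replaced by $\rho$, and let $\Theta=S\prod b_k^{m_k}$ be the inner factor of $a$. We call $F\in H^\infty$ a \emph{divisor} of $a$ if $|a|\le|F|\le1$ and $F(\ii\infty)=1$. A divisor has the form \eqref{fact}, with multiplicities at most $m_k$ and a measure between $0$ and $\nu$.

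The following convention lets us treat the zeros and the singular factor together. A \emph{place} $\zeta$ is either a zero $\lambda_k$ or a real point. Statements about real places are always meant $\rho$-almost everywhere, so they are empty if $\rho=0$. For a scalar $F\in H^\infty$ with singular measure $\rho_F$, define
\[
\ord_{\lambda_k}F=\text{order of vanishing at }\lambda_k,\qquad
\ord_\xi F=\frac{\dd\rho_F}{\dd\rho}(\xi).
\]
Here the derivative is that of the part of $\rho_F$ absolutely continuous with respect to $\rho$, and $\ord0=\infty$. The order of a matrix is the least order of its entries. Thus $\ord_\xi a=1$. Canonical factorization gives, for scalars,
\[
\ord(FG)=\ord F+\ord G,\qquad \ord(F+G)\ge\min(\ord F,\ord G).
\]
As $\eta\downarrow0$, the measures $-\log|F(\xi+\ii\eta)|\,\dd\xi$ converge vaguely to $-\log|F(\xi)|\,\dd\xi+\dd\rho_F$. Comparing singular parts, we get for an open interval $J$ and $\alpha,\delta>0$:
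\begin{equation}\label{local}
|F|\le C|S|^\alpha\ \text{ on }J\times(0,\delta)\quad\Longrightarrow\quad\ord_\xi F\ge\alpha\ \text{ for }\xi\in J .
\end{equation}

For $s=1,\dots,n+1$, define scalars $g_s$ and $n$-vectors $h_s$ in $H^\infty$ by $\ad[U_0]e_s=(g_s,-h_s^{\mathrm T})^{\mathrm T}$. By \eqref{evol},
\begin{equation}\label{cong}
g_su-\ee^{2\ii\theta}wh_s=a\,\ee^{\ii\theta}\Psi e_s .
\end{equation}

\begin{prop}\label{prop:ord}
At every place $\zeta$ the following hold.
\begin{enumerate}
\item[(i)] For the Jost solutions of any potential in $H^1$, $\ord_\zeta u=0$, and $\ord_\zeta(wy)=\ord_\zeta y$ for every vector $y\in H^\infty$.
\item[(ii)] There is an index $s$ with $\ord_\zeta g_s=\ord_\zeta h_s=0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{thm:jost}(iv), $\ord_\zeta u=0$, and some $n\times n$ submatrix $\hat w$ of $w$ has $\ord_\zeta\det\hat w=0$. The identity $\ad[\hat w]\hat wy=(\det\hat w)y$ gives (i). Up to sign, the $g_s$ are the minors of $w_0$, so one of them has order $0$. For that $s$, the vector $w_0h_s=g_su_0-ae_s$ has order $0$, because $\ord_\zeta a>0$.
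\end{proof}

We write $g_\zeta,h_\zeta$ for $g_s,h_s$ with the least such $s$. Near $\lambda_k$ put $c_k=h_{\lambda_k}/g_{\lambda_k}$. Then $c_k(\lambda_k)\ne0$, and \eqref{cong} gives
\begin{equation}\label{jet}
u=\ee^{2\ii\theta}wc_k+O\big((\lambda-\lambda_k)^{m_k}\big).
\end{equation}
The derivatives $c_k^{(j)}(\lambda_k)$, $j<m_k$, are the norming vectors $\mathbf B_j$ of \cite{YLS}, where the multiplicity is written $m_k+1$.

\section{Inverse problem}\label{sec:inv}

\subsection{Riemann--Hilbert problem}

The scattering data consist of $a$, $\beta$, and the pairs $(g_s,h_s)$ modulo $\Theta H^\infty$. Since $1/a$ can be very singular on $\R$, we state the RH problem without dividing by $a$.

\begin{problem}\label{rhp}
Given $(x,t)$, find an $(n+1)\times(n+1)$ matrix function $A$ with these properties:
\begin{itemize}
\item \textbf{Analyticity:} $A\in H^\infty$.
\item \textbf{Normalization:} $A(\ii\infty)=I$ and $\det A=a$.
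\item \textbf{Jump:} $A^\dagger A=\begin{pmatrix}1&\ee^{-2\ii\theta}\beta^\dagger\\ \ee^{2\ii\theta}\beta&I\end{pmatrix}$ almost everywhere on $\R$.
\item \textbf{Residues:} for each $s$, $\Theta^{-1}A\begin{pmatrix}g_s\\-\ee^{2\ii\theta}h_s\end{pmatrix}$ is bounded on bounded subsets of $\CC^+$.
\end{itemize}
\end{problem}

Under the assumptions of \cite{YLS}, put $M=A\diag(1/a,I)$ in $\CC^+$ and $M(\lambda)=(M(\bar\lambda)^\dagger)^{-1}$ in the lower half-plane. The last two conditions then become their jump and residue conditions. In place of a vanishing lemma we use the following variant of the uniqueness of matrix spectral factors.

\begin{lemma}\label{lem:uniq}
Let $A,B\in H^\infty$ be square matrices of the same size.
\begin{enumerate}
\item[(i)] For any vector $f$ and index $i$, each entry of $f_iA\ad[B]$ is a linear combination of the entries of $Af$ and $Bf$, with coefficients in $H^\infty$ independent of $f$.
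\item[(ii)] Suppose that $A(\ii\infty)=B(\ii\infty)=I$, that $A^\dagger A=B^\dagger B$ almost everywhere on $\R$, and that $\det A=\det B=\Delta$ is a divisor of $a$. If $\ord(A\ad[B])\ge\ord\Delta$ at every place, then $A=B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $L$ be the identity matrix with its $i$th column replaced by $f$. Then $f_iA\ad[B]=(AL)\ad[BL]$. Each term on the right contains either an entry of the column $Af$, or a cofactor that includes the column $Bf$.

(ii) The inner factor of $\Delta$ divides $A\ad[B]$. So $AB^{-1}$ is a bounded analytic matrix divided by an outer function. It is unitary on $\R$, so Smirnov's maximum principle gives $|AB^{-1}|\le1$. A contraction with determinant $1$ is unitary, and an analytic unitary matrix is constant. The constant is $I$.
\end{proof}

\begin{theorem}\label{thm:inv}
For the scattering data of any solution $q$, RH Problem \ref{rhp} has exactly one solution $A$, and $q(x,t)=\lim_{\eta\to\infty}2\eta\,A_{\mathrm{DL}}(\ii\eta)$.
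\end{theorem}

\begin{proof}
By Theorem \ref{thm:jost}, \eqref{beta} and \eqref{cong}, $U(x,t;\cdot)$ is a solution and yields $q$. Let $A$ be another. By Lemma \ref{lem:uniq}(i), $|g_sA\ad[U]|\le C|\Theta|$ on each bounded set, for every $s$. By \eqref{local} and Proposition \ref{prop:ord}(ii), $\ord(A\ad[U])\ge\ord a$ at every place. Lemma \ref{lem:uniq}(ii) gives $A=U$.
\end{proof}

\subsection{Reflectionless potentials}

We describe simple-pole multi-solitons by the usual dressing, or Blaschke--Potapov, product \cite{Pot}. Take any subset of the zeros, relabelled $\lambda_1,\lambda_2,\dots$ in the original order, and vectors $\gamma_k\in\CC^n$. Put $G_0=I$. Let $\Pi_k$ be the orthogonal projection onto the line spanned by $G_{k-1}(\lambda_k)(1,-\gamma_k^{\mathrm T})^{\mathrm T}$, and define
\begin{equation}\label{Qdef}
G_k=(I-\Pi_k+b_k\Pi_k)G_{k-1},\qquad
\mathcal Q\big[(\lambda_k,\gamma_k)_k\big]=-4\sum_k\eta_k(\Pi_k)_{\mathrm{DL}} .
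\end{equation}
The empty set gives $\mathcal Q=0$, and a single point gives
\begin{equation}\label{one}
\mathcal Q\big[(\lambda_1,\gamma)\big]=2\eta_1\frac{\gamma}{|\gamma|}\sech(\log|\gamma|).
\end{equation}
When $\gamma_k$ is $\ee^{2\ii\theta(x,t;\lambda_k)}$ times a constant vector, an imaginary point with a real vector gives a soliton. A pair $\lambda,-\bar\lambda$ with conjugate vectors gives a breather.

\begin{lemma}\label{lem:Q}
(i) We have $|\mathcal Q|\le2\sum\eta_k$, and $\mathcal Q$ is continuous under termwise convergence of the $\gamma_k$. It tends to $0$ if every $\gamma_k\to0$, or if every $|\gamma_k|\to\infty$.

(ii) Let $\phi\in H^1$ have Jost matrix $U_\phi=(u_\phi,w_\phi)$ with $\det U_\phi=\prod_kb_k$, the product being over the chosen subset. Define $\gamma_k$ by $u_\phi(0;\lambda_k)=w_\phi(0;\lambda_k)\gamma_k$. Then $\phi(x)=\mathcal Q[(\lambda_k,\ee^{2\ii\lambda_kx}\gamma_k)_k]$.
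\end{lemma}

\begin{proof}
(i) We have $|(\Pi_k)_{\mathrm{DL}}|\le1/2$, and $\sum\eta_k<\infty$ by \eqref{trace}. So it suffices to treat each $\Pi_k$ separately. The matrix $G_{k-1}(\lambda_k)$ and its inverse are bounded independently of the vectors, and continuity follows by induction. In the two limits, the line spanned by $(1,-\gamma_k^{\mathrm T})^{\mathrm T}$ approaches $\CC e_1$ or $e_1^\perp$. By induction the off-diagonal blocks of $G_{k-1}(\lambda_k)$ tend to $0$, and hence so do those of $\Pi_k$.

(ii) By translation we may take $x=0$. Since $|\det U_\phi|=1$ on $\R$, Theorem \ref{thm:jost}(i) shows that $U_\phi$ is unitary there. Put $V_k=U_\phi G_k^{-1}$. If $V_{k-1}\in H^\infty$, then $V_{k-1}(\lambda_k)\Pi_k=0$, so $V_k\in H^\infty$. Each $V_k$ is unitary on $\R$, hence a contraction in $\CC^+$.

Since $|b_k-1|\le2\eta_k/\eta$, the limit $G=\lim G_k$ exists, with $G(\ii\infty)=I$ and $\det G=\det U_\phi$. Thus $U_\phi G^{-1}$ is an analytic contraction with determinant $1$, and $U_\phi=G$. Now write $G-I=\sum(b_k-1)\Pi_kG_{k-1}$, and apply Theorem \ref{thm:jost}(ii) and dominated convergence.
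\end{proof}

\section{Soliton resolution}\label{sec:res}

\subsection{Limits of translates}

Let $q$ be a solution. Note that $\operatorname{Im}\theta=\eta(x+12\xi^2t-4\eta^2t)$. For each zero $\lambda_k$ and $0\le l<m_k$, put
\begin{equation}\label{tracks}
\begin{gathered}
v_k=4\eta_k^2-12\xi_k^2,\qquad \omega_k=2\ii(v_k+12\lambda_k^2)=-16\eta_k(3\xi_k+\ii\eta_k)\ne0,\\
X_{k,l}(t)=v_kt+\frac{m_k-1-2l}{2\eta_k}\log t .
\end{gathered}
\end{equation}

Consider a sequence $(x_j,t_j)$ with $t_j\to\infty$. Put $T_j=|x_j|+t_j$, and write $\theta_j,u_j,w_j$ for $\theta,u,w$ at $(x_j,t_j)$. We call the sequence \emph{admissible} if
\begin{itemize}
\item $q(\cdot+x_j,t_j)$ converges locally uniformly to some $\phi\in H^1$;
\item $U(x+x_j,t_j;\lambda)$ converges locally uniformly on $\R\times\CC^+$ to some $U_\infty=(u_\infty,w_\infty)$;
\item $\theta_j'/T_j=(x_j+12t_j\lambda^2)/T_j$ converges to a polynomial $\vartheta$, necessarily nonzero;
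\item each $x_j-X_{k,l}(t_j)$ converges in $[-\infty,\infty]$.
\end{itemize}
By \eqref{H1}, Theorem \ref{thm:jost}(i) and a diagonal argument, every sequence has an admissible subsequence.

In this subsection and the next we fix an admissible sequence. Let $U_\phi$ be the Jost matrix of $\phi$ and $a_\phi=\det U_\phi$. Unless $x$ is mentioned, $U_\infty$ and $U_\phi$ are evaluated at $x=0$. Constants do not depend on $j$. If $\pm\vartheta>0$ on a compact interval $J$, there are $c,\delta>0$ such that for large $j$
\begin{equation}\label{sign}
\pm\operatorname{Im}\theta_j\ge cT_j\eta\quad\text{on }J\times[0,\delta].
\end{equation}

\begin{prop}\label{prop:dD}
There are a scalar $d$ and an $n\times n$ matrix $D$ in $H^\infty$, with $|d|,|D|\le1$, $d(\ii\infty)=1$ and $D(\ii\infty)=I$, such that
\begin{equation}\label{split}
u_\infty=u_\phi d,\qquad w_\infty=w_\phi D,\qquad a=d\,a_\phi\det D .
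\end{equation}
In particular, $d$, $a_\phi$ and $\det D$ are divisors of $a$. At every place,
\begin{equation}\label{ordD}
\ord_\zeta(Dh_\zeta)\le\ord_\zeta\det D .
\end{equation}
\end{prop}

\begin{proof}
The limits $u_\infty,w_\infty$ solve \eqref{ode} with potential $\phi$ and have norm at most $1$ for all $x$. Let $a_\phi(\lambda)\ne0$. Then $u_\infty=u_\phi d+\ee^{2\ii\lambda x}w_\phi f$, with $d$ and $f$ independent of $x$. Since $U_\phi^{-1}$ is bounded in $x$, letting $x\to-\infty$ gives $f=0$ and then $|d|\le1$. Letting $x\to+\infty$ gives in the same way $w_\infty=w_\phi D$ with $|D|\le1$.

The matrix $\diag(d,D)=U_\phi^{-1}U_\infty$ is meromorphic and bounded, hence analytic. It tends to $I$ at $\ii\infty$ by Theorem \ref{thm:jost}(ii). Taking determinants completes \eqref{split}. Finally, \eqref{ordD} follows from $\ad[D]Dh_\zeta=(\det D)h_\zeta$.
\end{proof}

The factor $d$ records the part of the solution that has escaped to the left of $x_j$, and $D$ the part that has escaped to the right. The next two lemmas show that together they absorb the whole measure $\nu$.

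\begin{lemma}\label{lem:ac}
Almost everywhere on $\R$, $|a_\phi|=1$ and $D^\dagger D=I-\mathbf 1_{\{\vartheta<0\}}\beta\beta^\dagger$.
\end{lemma}

\begin{proof}
If $F_j$ is bounded in $H^\infty$, then
\begin{equation}\label{RL}
F_j\ee^{\pm2\ii\theta_j}\to0\quad\text{weak-$*$ in }L^\infty(\{\pm\vartheta>0\}).
\end{equation}
Indeed, by density it suffices to integrate over a compact interval $J$ in this set. Moving the integral to the other three sides of the rectangle in \eqref{sign} shows that it is $O(1/T_j)$. Also, bounded convergence in $\CC^+$ implies that $u_j\to u_\infty$ and $w_j\to w_\infty$ weak-$*$ on $\R$.

By Theorem \ref{thm:jost}(i) and \eqref{beta}, on $\R$ we have
\[
|u_j-\ee^{2\ii\theta_j}w_j\beta|=|a|,\qquad
(w_j-\ee^{-2\ii\theta_j}u_j\beta^\dagger)^\dagger(w_j-\ee^{-2\ii\theta_j}u_j\beta^\dagger)=I-\beta\beta^\dagger .
\]
Take weak limits using \eqref{RL}. Pointwise upper bounds on norms survive weak limits, and $|u_\phi|=1$, $w_\phi^\dagger w_\phi=I$. Hence
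\[
|d|\le|a|\ \text{ on }\{\vartheta>0\},\qquad D^\dagger D\le I-\beta\beta^\dagger\ \text{ on }\{\vartheta<0\}.
\]
The second inequality gives $|\det D|\le|a|$ on $\{\vartheta<0\}$.

Now $0<|a|=|d||a_\phi||\det D|$ almost everywhere, and each factor is at most $1$. This forces $|a_\phi|=1$. It also forces $|\det D|=1$ on $\{\vartheta>0\}$ and $|\det D|=|a|$ on $\{\vartheta<0\}$. Two ordered positive definite matrices with equal determinants are equal, which gives the formula for $D^\dagger D$.
\end{proof}

\begin{lemma}\label{lem:sing}
The function $a_\phi$ has no singular factor. At real places $\xi$ we have $\ord_\xi(Dh_\xi)=\ord_\xi\det D$. This number is $0$ where $\vartheta>0$ and $1$ where $\vartheta<0$.
\end{lemma}

\begin{proof}
Fix $s$ and put
\[
f_j=g_su_j,\qquad y_j=w_jh_s,\qquad F_j=f_j-\ee^{2\ii\theta_j}y_j .
\]
The sequences $f_j,y_j$ are bounded in $H^\infty$. Let $f_\infty,y_\infty$ be their limits. At the real places where $s$ is the chosen index, Proposition \ref{prop:ord} gives
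\begin{equation}\label{ords}
\ord f_\infty=\ord d,\qquad \ord y_\infty=\ord(Dh_s)\le\ord\det D .
\end{equation}
By \eqref{split},
\begin{equation}\label{sum}
\ord d+\ord a_\phi+\ord\det D=1 .
\end{equation}

\emph{Step 1: a uniform bound.} We use only bounded open intervals $J$ at whose endpoints $S$ has a nonzero nontangential limit. Lebesgue-almost every point can serve as an endpoint. Then $1/S$ is bounded on the top and the vertical sides of $\mathcal R=J\times(0,\delta)$, and $|S|=1$ almost everywhere on the bottom. By \eqref{cong}, $F_j/S$ is bounded on $\mathcal R$ for each $j$.

Suppose that $|\ee^{2\ii\theta_j}|\le\ee^{M_j\eta}$ on $\mathcal R$, with $M_j\ge0$. The maximum principle for the bounded function $\ee^{\ii M_j\lambda}F_j/S$ gives
\begin{equation}\label{Fbound}
|F_j|\le C\ee^{M_j\eta}|S|\quad\text{on }\mathcal R .
\end{equation}

\emph{Step 2: away from the zeros of $\vartheta$.} If $\vartheta>0$ on $\bar J$ and $\delta$ is small, \eqref{sign} allows $M_j=0$ and shows that $F_j\to f_\infty$ in $\mathcal R$. Hence $|f_\infty|\le C|S|$. By \eqref{local}, \eqref{ords} and \eqref{sum}, $\ord d=1$ and $\ord\det D=0$ on $J$. If $\vartheta<0$ on $\bar J$, the same argument for $\ee^{-2\ii\theta_j}F_j$ gives $|y_\infty|\le C|S|$, so $\ord\det D=1$ on $J$.

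\emph{Step 3: arbitrary intervals.} This step is needed because $\rho$ may have an atom at a zero of $\vartheta$. Take any $J$ as in Step 1 and $\delta=1$. Then \eqref{Fbound} holds with $M_j=CT_j$. Consider the Wronskian-type matrix
\begin{equation}\label{wron}
W_j=f_j'y_j^{\mathrm T}-y_j'f_j^{\mathrm T}-2\ii\theta_j'f_jy_j^{\mathrm T}
=(F_j'-2\ii\theta_j'F_j)y_j^{\mathrm T}-y_j'F_j^{\mathrm T}.
\end{equation}
The second form follows by substituting $f_j=F_j+\ee^{2\ii\theta_j}y_j$.

Let $J_1$ be an interval as in Step 1 with $\bar J_1\subset J$, and put $\mathcal R_j=J_1\times(1/T_j,1)$. On its closure $|f_j'|+|y_j'|+|\theta_j'|\le CT_j$ by Cauchy's estimate, so $|W_j|\le CT_j$. Fix $0<\varepsilon<1$ and put $\alpha=(1-\varepsilon)/(1+\varepsilon)$. On the top and the vertical sides of $\mathcal R_j$, where $1/S$ is bounded, we get
\begin{equation}\label{Wbound}
|W_j|\le C_\varepsilon T_j|S|^\alpha .
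\end{equation}

Now let $\lambda$ lie on the bottom side. Harnack's inequality for $-\log|S|$ shows that $|S|\le|S(\lambda)|^\alpha$ on the disc of radius $\varepsilon/T_j$ about $\lambda$. On this disc $M_j\eta$ is bounded. So \eqref{Fbound} and Cauchy's estimate give
\[
|F_j(\lambda)|+T_j^{-1}|F_j'(\lambda)|\le C_\varepsilon|S(\lambda)|^\alpha .
\]
By the second form in \eqref{wron}, \eqref{Wbound} holds on the bottom side too. The maximum principle for $W_j/S^\alpha$ extends it to $\mathcal R_j$.

Divide by $T_j$ and let $j\to\infty$ at a fixed $\lambda$. Since $f_j'$ and $y_j'$ converge there, we obtain
\[
|\vartheta f_\infty y_\infty^{\mathrm T}|\le C_\varepsilon|S|^\alpha\quad\text{on }J_1\times(0,1).
\]
The rational function $\vartheta/(\lambda+\ii)^2$ has no singular factor. So \eqref{local} and $\varepsilon\to0$ give $\ord f_\infty+\ord y_\infty\ge1$ at all real places. With \eqref{ords} and \eqref{sum}, this yields $\ord a_\phi=0$ and $\ord(Dh_s)=\ord\det D$ wherever $s$ is the chosen index. This covers all real places as $s$ varies. The singular measure of $a_\phi$ is at most $\rho$, so it vanishes.
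\end{proof}

\subsection{Splitting of multiple poles}

We use a classical property of the Pad\'e approximants of the exponential \cite[Section 1.2]{BGM}.
\begin{itemize}
\item[(P)] Let $p,r\ge0$, and let $P,R$ be polynomials, not both zero, with $\deg P\le p$ and $\deg R\le r$. Then $P(Z)-\ee^ZR(Z)$ vanishes at $0$ to order at most $p+r+1$. If this order is attained, then $\deg P=p$, $\deg R=r$, and the leading coefficient of $R$ is $(-1)^rp!/r!$ times that of $P$.
\end{itemize}

\begin{lemma}\label{lem:pole}
Fix $k$, and put $p=\ord_{\lambda_k}d$ and $r=\ord_{\lambda_k}(Dc_k)$. Then $r=\ord_{\lambda_k}\det D$. The difference $x_j-X_{k,l}(t_j)$ tends to $-\infty$ for exactly $r$ values of $l$, and to $+\infty$ for exactly $p$ values. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $p+r=m_k$, and $a_\phi(\lambda_k)\ne0$.
\item[(ii)] $p+r=m_k-1$, the sequence $x_j-X_{k,r}(t_j)$ is bounded, and $\lambda_k$ is a simple zero of $a_\phi$. In this case $u_\phi(\lambda_k)=w_\phi(\lambda_k)\gamma_k$ with
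\begin{equation}\label{gamma}
\gamma_k=(-1)^r\frac{r!}{p!}\,\lim_{j\to\infty}\ee^{2\ii\theta_j(\lambda_k)}(\omega_kt_j)^{p-r}\,
\lim_{\lambda\to\lambda_k}(\lambda-\lambda_k)^{p-r}\frac{D(\lambda)c_k(\lambda)}{d(\lambda)},
\end{equation}
and both limits exist.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m=m_k$ and $z=\lambda-\lambda_k$. By \eqref{split} and \eqref{ordD},
\begin{equation}\label{count}
p+r+\ord_{\lambda_k}a_\phi\le p+\ord_{\lambda_k}\det D+\ord_{\lambda_k}a_\phi=m .
\end{equation}
By Proposition \ref{prop:ord}(i), the limits $u_*=\lim_{z\to0}z^{-p}u_\infty$ and $y_*=\lim_{z\to0}z^{-r}w_\infty c_k$ are nonzero. Choose a row vector $\ell$ with $\ell u_*\ne0$ and $\ell y_*\ne0$.

By Hurwitz's theorem, on a fixed small disc about $z=0$ we have $\ell u_j=P_j\varphi_j$ and $\ell w_jc_k=R_j\tilde\varphi_j$. Here $P_j,R_j$ are monic polynomials in $z$ of degrees $p,r$ whose roots tend to $0$, and $\varphi_j,\tilde\varphi_j$ converge uniformly to zero-free functions. Then \eqref{jet} becomes
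\begin{equation}\label{pade}
P_j=E_j\Phi_jR_j+O(z^m),\qquad E_j=\ee^{2\ii\theta_j(\lambda_k)}\frac{\tilde\varphi_j(0)}{\varphi_j(0)},\qquad
\Phi_j=\frac{\ee^{2\ii\theta_j}\tilde\varphi_j}{E_j\varphi_j}.
\end{equation}
Note that $\Phi_j(0)=1$ and $|E_j|\asymp\ee^{-2\eta_k(x_j-v_kt_j)}$. By admissibility, $x_j/t_j$ has a limit $v\in[-\infty,\infty]$.

Suppose first that $v\ne v_k$. Then $|x_j-v_kt_j|\ge cT_j$, while the first $m$ Taylor coefficients of $\Phi_j^{\pm1}$ are $O(T_j^m)$. If $v>v_k$, \eqref{pade} shows that all coefficients of $P_j$ of degree less than $m$ tend to $0$. As $P_j$ is monic, $p=m$. If $v<v_k$, we get $r=m$ in the same way. By \eqref{count}, all the assertions hold, with alternative (i).

Now let $v=v_k$, and put $\tau_j=\omega_kt_j$. Then $2\ii\theta_j'(\lambda_k)/\tau_j\to1$, so $\Phi_j(Z/\tau_j)\to\ee^Z$ locally uniformly. Define
\[
\hat P_j(Z)=\tau_j^pP_j(Z/\tau_j),\qquad \hat R_j(Z)=\tau_j^rR_j(Z/\tau_j),\qquad K_j=E_j\tau_j^{p-r}.
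\]
The polynomials $\hat P_j,\hat R_j$ are monic. Divide the pair $(\hat P_j,K_j\hat R_j)$ by the norm of its coefficient vector. By \eqref{pade}, every limit point $(P,R)$ is a nonzero pair with $P-\ee^ZR=O(Z^m)$. By (P), $m\le p+r+1$. With \eqref{count}, this leaves two cases.

\emph{Case $p+r=m-1$.} Property (P), applied to every limit point, gives $K_j\to(-1)^rp!/r!$. Since $p-r=m-1-2r$, we have $|K_j|\asymp\ee^{-2\eta_k(x_j-X_{k,r}(t_j))}$. So $x_j-X_{k,r}(t_j)$ is bounded, which gives the two counts.

It also follows that $\ee^{2\ii\theta_j(\lambda_k)}\tau_j^{p-r}$ has a limit $E_*$, and that
\[
E_*\,\ell y_*=(-1)^r\frac{p!}{r!}\,\ell u_* .
\]
The number $E_*$ does not depend on $\ell$, which ranges over a dense set. Hence $u_*=(-1)^r(r!/p!)E_*y_*$. By \eqref{split}, this says $u_\phi(\lambda_k)=w_\phi(\lambda_k)\gamma_k$ with $\gamma_k$ as in \eqref{gamma}. In particular $a_\phi(\lambda_k)=0$. By \eqref{count}, the zero is simple and $\ord_{\lambda_k}\det D=r$.

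\emph{Case $p+r=m$.} By \eqref{count}, $a_\phi(\lambda_k)\ne0$ and $\ord_{\lambda_k}\det D=r$. We claim that $K_j=o(\tau_j)$ if $p\ge1$. It suffices to consider a subsequence along which $|K_j|\to\infty$ and the normalized pairs converge. The limit has $\deg P\le p-1$. Property (P) with $p-1$ in place of $p$ then gives $\deg P=p-1$ and $\deg R=r$. Thus $|K_j|$ is comparable to the modulus of the coefficient of $Z^{p-1}$ in $\hat P_j$. That coefficient is $-\tau_j$ times the sum of the roots of $P_j$, so it is $o(\tau_j)$, as claimed.

Since $|K_j/\tau_j|\asymp\ee^{-2\eta_k(x_j-X_{k,r}(t_j))}$, we get $x_j-X_{k,r}(t_j)\to+\infty$ if $p\ge1$. If $r\ge1$, exchanging the roles of the two polynomials gives $1/K_j=o(\tau_j)$, that is, $x_j-X_{k,r-1}(t_j)\to-\infty$. This gives the two counts.
\end{proof}

\subsection{Long-time asymptotics}

A \emph{cluster} $\Gamma$ is a maximal set of pairs $(k,l)$ for which the functions $X_{k,l}$ coincide. We write $X_\Gamma$ for this function and $v_\Gamma$ for the common velocity $v_k$. Each $k$ occurs at most once in a cluster, and in exactly $m_k$ clusters. If no velocities coincide except those of $\lambda_k$ and $-\bar\lambda_k$, each cluster corresponds to one soliton or one breather.

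We call $\Gamma$ \emph{regular} if $\rho$ has no atom at a real root of $v_\Gamma+12\xi^2$. This is automatic if $v_\Gamma>0$ or if $\rho$ has no atoms. Put $J_\Gamma=\{\xi\in\R:v_\Gamma+12\xi^2<0\}$, and let $r_k$ be the number of $l$ with $X_{k,l}-X_\Gamma\to+\infty$. Define
\begin{equation}\label{Delta}
\Delta_\Gamma=\prod_kb_k^{r_k}\exp\left(\frac\ii\pi\int_{J_\Gamma}\frac{\dd\nu(\xi')}{\xi'-\lambda}\right),\qquad
d_\Gamma=\frac{a}{\Delta_\Gamma\prod_{(k,l)\in\Gamma}b_k}.
\end{equation}
The next matrix is the analogue of the function $\delta$ of Deift and Zhou \cite{DZ}. For $n=1$ it is simply $\Delta_\Gamma$.

\begin{prop}\label{prop:DG}
For a regular cluster $\Gamma$ there is exactly one $n\times n$ matrix $D_\Gamma\in H^\infty$ such that
\begin{equation}\label{DG}
\begin{gathered}
D_\Gamma(\ii\infty)=I,\qquad\det D_\Gamma=\Delta_\Gamma,\qquad D_\Gamma^\dagger D_\Gamma=I-\mathbf 1_{J_\Gamma}\beta\beta^\dagger\ \text{ a.e. on }\R,\\
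\ord_\zeta(D_\Gamma h_\zeta)\ge\ord_\zeta\Delta_\Gamma\ \text{ at every place }\zeta .
\end{gathered}
\end{equation}
Every admissible sequence with $x_j=X_\Gamma(t_j)$ has $D=D_\Gamma$ and $d=d_\Gamma$.
\end{prop}

\begin{proof}
For such a sequence, $\vartheta$ is a positive multiple of $v_\Gamma+12\lambda^2$. Lemmas \ref{lem:ac}, \ref{lem:sing} and \ref{lem:pole} determine the boundary modulus, the singular measure and the zeros of the divisor $\det D$. Regularity is used for the singular measure. They give $\det D=\Delta_\Gamma$, the other conditions in \eqref{DG}, and $a_\phi=\prod_{(k,l)\in\Gamma}b_k$. This proves existence and $d=d_\Gamma$.

Let $A$ and $B$ both satisfy \eqref{DG}. At each place apply Lemma \ref{lem:uniq}(i) to $f=h_\zeta$, with $f_i$ an entry of order $0$. This gives $\ord(A\ad[B])\ge\ord\Delta_\Gamma$, so $A=B$ by Lemma \ref{lem:uniq}(ii).
\end{proof}

\begin{theorem}[Soliton resolution]\label{thm:main}
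Let $q$ be a solution of \eqref{eq} with arbitrary initial datum in $H^1(\R;\R^n)$.

(a) There are functions $\gamma_{k,l}:[1,\infty)\to\CC^n$, each bounded and bounded away from $0$, such that
\begin{equation}\label{main}
\lim_{t\to\infty}\ \sup_{x\in\R}\Big|q(x,t)-\sum_\Gamma q_\Gamma(x,t)\Big|=0,
\end{equation}
where
\[
q_\Gamma(x,t)=\mathcal Q\Big[\big(\lambda_k,\ee^{2\ii\lambda_k(x-X_\Gamma(t))}\gamma_{k,l}(t)\big)_{(k,l)\in\Gamma}\Big].
\]
The series converges absolutely and uniformly in $(x,t)$.

(b) For all regular clusters simultaneously, one can take
\begin{equation}\label{explicit}
q_\Gamma(x,t)=\mathcal Q\Big[\big(\lambda_k,\ee^{2\ii\theta(x,t;\lambda_k)}(\omega_kt)^{m_k-1-2l}C_{k,l}\big)_{(k,l)\in\Gamma}\Big]
\end{equation}
with the constant nonzero vectors
\begin{equation}\label{Ckl}
C_{k,l}=\frac{(-1)^l\,l!}{(m_k-1-l)!}\lim_{\lambda\to\lambda_k}(\lambda-\lambda_k)^{m_k-1-2l}\,\frac{D_\Gamma(\lambda)c_k(\lambda)}{d_\Gamma(\lambda)} .
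\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: one cluster.} Let $\Omega_\Gamma$ be the set of limit points of $q(\cdot+X_\Gamma(t),t)$ as $t\to\infty$, in the metrizable topology of locally uniform convergence. Each $\phi\in\Omega_\Gamma$ comes from an admissible sequence with $x_j=X_\Gamma(t_j)$. By Lemmas \ref{lem:ac}, \ref{lem:sing} and \ref{lem:pole}, $a_\phi=\prod_{(k,l)\in\Gamma}b_k$. By Lemma \ref{lem:Q}(ii),
\[
\phi(x)=\mathcal Q\big[(\lambda_k,\ee^{2\ii\lambda_kx}\gamma_k)_{(k,l)\in\Gamma}\big],
\]
where $\gamma_k$ is given by \eqref{gamma} with $r=l$ and $p=m_k-1-l$.

We claim that $|\gamma_k|$ has positive upper and lower bounds independent of $\phi\in\Omega_\Gamma$. The first limit in \eqref{gamma} has modulus $|\omega_k|^{p-r}$. The leading Taylor coefficients at $\lambda_k$ of $d$, $a_\phi$, $\det D$ and $Dc_k$ are bounded above by Cauchy's estimate. The first three have a fixed nonzero product by \eqref{split}, so they are also bounded below. The fourth is bounded below because $\ad[D]Dc_k=(\det D)c_k$. This proves the claim.

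By \eqref{H1} the translates of $q$ form a precompact set. So we can choose $\phi^t\in\Omega_\Gamma$ whose distance to $q(\cdot+X_\Gamma(t),t)$ tends to $0$. Let $\gamma_{k,l}(t)$ be the vector $\gamma_k$ of $\phi^t$. Then
\begin{equation}\label{loc}
(q-q_\Gamma)(\cdot+X_\Gamma(t),t)\to0\quad\text{locally uniformly}.
\end{equation}

If $\Gamma$ is regular, take instead
\[
\gamma_{k,l}(t)=\ee^{2\ii\theta(X_\Gamma(t),t;\lambda_k)}(\omega_kt)^{m_k-1-2l}C_{k,l}.
\]
This has constant nonzero modulus and gives \eqref{explicit}. Along every admissible sequence with $x_j=X_\Gamma(t_j)$, Proposition \ref{prop:DG} and \eqref{gamma} give $\gamma_{k,l}(t_j)\to\gamma_k$. By the continuity in Lemma \ref{lem:Q}(i), \eqref{loc} holds for this choice too.

\emph{Step 2: uniformity in $x$.} We have $|q_\Gamma|\le2\sum_{(k,l)\in\Gamma}\eta_k$, and these bounds are summable over $\Gamma$ by \eqref{trace}. If \eqref{main} fails, there is an admissible sequence $(x_j,t_j)$ along which $|q-\sum q_\Gamma|$ stays above a positive constant.

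If $x_j-X_\Gamma(t_j)\to\pm\infty$, then $q_\Gamma(x_j,t_j)\to0$ by Lemma \ref{lem:Q}(i) and the bounds on $\gamma_{k,l}$. By dominated convergence, the sum over all such $\Gamma$ tends to $0$. Since the difference of two distinct functions $X_\Gamma$ tends to $\pm\infty$, at most one cluster remains. If one does, then $(q-q_\Gamma)(x_j,t_j)\to0$ by \eqref{loc}. If none does, Lemmas \ref{lem:ac}, \ref{lem:sing} and \ref{lem:pole} give $a_\phi=1$. Then $\phi=0$ by Lemma \ref{lem:Q}(ii), so $q(x_j,t_j)\to0$. Both cases contradict the choice of the sequence.
\end{proof}

\begin{corollary}
A solution satisfies $\|q(\cdot,t)\|_\infty\to0$ as $t\to\infty$ if and only if $a$ has no zeros in $\CC^+$.
\end{corollary}

\begin{proof}
Without zeros, the sum in \eqref{main} is empty. Otherwise there is a cluster $\Gamma$. Every $\phi\in\Omega_\Gamma$ has $a_\phi\ne1$, so it is nonzero.
\end{proof}

\subsection{Explicit soliton trains}

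Let $\lambda_1=\ii\eta_1$ be a zero of $a$ of multiplicity $m$, and suppose that no other zero has velocity $4\eta_1^2$. The rest of the scattering data is arbitrary. The clusters $\Gamma_l=\{(1,l)\}$, $0\le l<m$, are regular. Put
\[
D_0=D_{\Gamma_0},\qquad d_0=\frac{a}{b_1^m\det D_0}.
\]
If no zero has a larger velocity, then $D_0=I$. Define analytic germs $y_l$ at $\lambda_1$ and vectors $\mathbf p_l$ by
\begin{equation}\label{rec}
y_0=\frac{D_0c_1}{d_0},\qquad \mathbf p_l=y_l(\lambda_1),\qquad y_{l+1}=\pi_ly_l+\frac{(I-\pi_l)y_l}{b_1},
\end{equation}
where $\pi_l$ is the orthogonal projection onto $\CC\mathbf p_l$.

\begin{corollary}\label{cor:train}
The vectors $\mathbf p_0,\dots,\mathbf p_{m-1}$ are real and nonzero. The contribution of $\lambda_1$ to \eqref{main} is
\[
\sum_{l=0}^{m-1}(-1)^l\frac{\mathbf p_l}{|\mathbf p_l|}\,2\eta_1\sech\big(2\eta_1(x-x_l(t))\big),
\]
where
\[
2\eta_1x_l(t)=8\eta_1^3t+(m-1-2l)\log(32\eta_1^3t)+\log\frac{l!\,|\mathbf p_l|}{(m-1-l)!}.
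\]
The angle $\alpha_l$ between the polarizations of solitons $l$ and $l+1$ lies in $(\pi/2,\pi]$, and their distance obeys
\begin{equation}\label{gap}
\ee^{2\eta_1(x_l-x_{l+1})}=\frac{(32\eta_1^3t)^2\,|\cos\alpha_l|}{(l+1)(m-1-l)} .
\end{equation}
\end{corollary}

\begin{proof}
The matrix $D_0(\lambda_1)$ is invertible, so $\mathbf p_0\ne0$. By \eqref{rec}, $\pi_l\mathbf p_{l+1}=\mathbf p_l$, so every $\mathbf p_l$ is nonzero. Put $D_{l+1}=(I-\pi_l+b_1\pi_l)D_l$. Then $\det D_l=b_1^l\det D_0$ and $D_lc_1=d_0b_1^ly_l$. Hence $D_l$ satisfies \eqref{DG} for $\Gamma_l$. It follows that $D_{\Gamma_l}=D_l$ and $d_{\Gamma_l}=d_0b_1^{m-1-l}$.

Since $(\lambda-\lambda_1)/b_1\to2\ii\eta_1$, formula \eqref{Ckl} gives
\[
C_{1,l}=\frac{(-1)^l\,l!}{(m-1-l)!}(2\ii\eta_1)^{m-1-2l}\mathbf p_l .
\]
Now use $2\ii\eta_1\omega_1=32\eta_1^3$, \eqref{explicit} and \eqref{one}. The vector $\mathbf p_l$ is real by \eqref{loc}, because $q$ is real. Finally, $\pi_l\mathbf p_{l+1}=\mathbf p_l$ gives $\cos\alpha_l=-|\mathbf p_l|/|\mathbf p_{l+1}|$, and \eqref{gap} follows.
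\end{proof}

For $n=1$ all $\mathbf p_l$ are equal, and we recover the familiar train of alternating signs. For $n\ge2$, solitons that come from the same pole generally point in different directions. The relation \eqref{gap} between angles and distances is unaffected by the radiation and by the other solitons.

As an example, take the sixth-order pole in Figure 1 of \cite{YLS}. There $a=b_1^6$, and $c_1$ is a scalar function times $(1,(\lambda-\lambda_1)^2,(\lambda-\lambda_1)^4)^{\mathrm T}$. As long as a component of $y_l$ vanishes at $\lambda_1$, the recursion \eqref{rec} simply divides it by $b_1$. Hence $q_2$ is absent from the two leading solitons and first appears in the third. Likewise $q_3$ is absent from the four leading solitons and first appears in the fifth. This explains why the components of a multi-pole solution can show different numbers of wave packets.

\begin{remark}
Two questions are not settled here. For a cluster that is not regular, Theorem \ref{thm:main} gives the eigenvalues of the profile and its position up to a bounded error, but no limiting formula for $\gamma_{k,l}(t)$. Also, Theorem \ref{thm:inv} concerns data that come from a potential, and does not characterize the range of the scattering map on $H^1$.
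\end{remark}

\begin{thebibliography}{99}
\bibitem{ZK} Zabusky N.J., Kruskal M.D.: Interaction of ``solitons'' in a collisionless plasma and the recurrence of initial states. Phys. Rev. Lett. \textbf{15}, 240--243 (1965)
\bibitem{ZS} Zakharov V.E., Shabat A.B.: Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. Soviet Phys. JETP \textbf{34}, 62--69 (1972)
\bibitem{AKNS} Ablowitz M.J., Kaup D.J., Newell A.C., Segur H.: The inverse scattering transform-Fourier analysis for nonlinear problems. Stud. Appl. Math. \textbf{53}, 249--315 (1974)
\bibitem{DZ} Deift P., Zhou X.: A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation. Ann. of Math. \textbf{137}, 295--368 (1993)
\bibitem{WO} Wadati M., Ohkuma K.: Multiple-pole solutions of the modified Korteweg--de Vries equation. J. Phys. Soc. Jpn. \textbf{51}, 2029--2035 (1982)
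\bibitem{Olm} Olmedilla E.: Multiple pole solutions of the nonlinear Schr\"odinger equation. Phys. D \textbf{25}, 330--346 (1987)
\bibitem{Sch} Schiebold C.: Asymptotics for the multiple pole solutions of the nonlinear Schr\"odinger equation. Nonlinearity \textbf{30}, 2930--2981 (2017)
\bibitem{ZL} Zhang X., Ling L.: Asymptotic analysis of high order soliton for the Hirota equation. arXiv:2008.12631
\bibitem{BJM} Borghese M., Jenkins R., McLaughlin K.D.T.-R.: Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation. arXiv:1604.07436
\bibitem{CL} Chen G., Liu J.: Soliton resolution for the modified KdV equation. arXiv:1907.07115
\bibitem{WCF} Wang Z., Chen M., Fan E.: Long time asymptotics for the focusing nonlinear Schr\"odinger equation in the solitonic region with the presence of high-order discrete spectrum. arXiv:2104.07301
\bibitem{Kam} Kamvissis S.: Long time behavior for the focusing nonlinear Schroedinger equation with real spectral singularities. Comm. Math. Phys. \textbf{180}, 325--341 (1996)
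\bibitem{Zhou} Zhou X.: Direct and inverse scattering transforms with arbitrary spectral singularities. Comm. Pure Appl. Math. \textbf{42}, 895--938 (1989)
\bibitem{GGM} Gassot L., G\'erard P., Miller P.D.: A proof of the soliton resolution conjecture for the Benjamin--Ono equation. arXiv:2601.10488
\bibitem{XChen} Chen X.: Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS. arXiv:2608.02534
\bibitem{Man} Manakov S.V.: On the theory of two-dimensional stationary self-focusing of electromagnetic waves. Soviet Phys. JETP \textbf{38}, 248--253 (1974)
\bibitem{LS} Ling L., Su H.: Nonlinear stability of vector multi-solitons in coupled NLS and modified KdV equations. arXiv:2510.12129
\bibitem{HLS} Huang Y., Ling L., Su H.: Asymptotic stability of multi-solitons for coupled nonlinear Schr\"odinger equations via the $\bar\partial$-method. arXiv:2609.16480
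\bibitem{JLiu} Liu J.: $L^2$-Sobolev space bijectivity of the inverse scattering of a $3\times3$ AKNS system. arXiv:1807.05690
\bibitem{YLS} Yang Z., Liu H., Shen J.: Real-valued vector modified Korteweg--de Vries equation: solitons featuring multiple poles. arXiv:2501.02719
\bibitem{Tsai} Tsai Y.-J.: $SU(2)$ nonlinear Fourier transform. Ph.D. thesis, University of California, Los Angeles (2005)
\bibitem{ABOT} Alexis M., Becker L., Oliveira e Silva D., Thiele C.: An $SU(2n)$-valued nonlinear Fourier transform. arXiv:2601.03987
\bibitem{MM} Martel Y., Merle F.: Asymptotic stability of solitons for subcritical generalized KdV equations. Arch. Ration. Mech. Anal. \textbf{157}, 219--254 (2001)
\bibitem{Rem} Remling C.: The absolutely continuous spectrum of Jacobi matrices. Ann. of Math. \textbf{174}, 125--171 (2011)
\bibitem{Gar} Garnett J.B.: Bounded Analytic Functions. Springer, New York (2007)
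\bibitem{KPV} Kenig C.E., Ponce G., Vega L.: Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle. Comm. Pure Appl. Math. \textbf{46}, 527--620 (1993)
\bibitem{Pot} Potapov V.P.: The multiplicative structure of $J$-contractive matrix functions. Amer. Math. Soc. Transl. (2) \textbf{15}, 131--243 (1960)
\bibitem{BGM} Baker G.A., Graves-Morris P.: Pad\'e Approximants, 2nd edn. Cambridge University Press, Cambridge (1996)
\end{thebibliography}
\end{document}
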